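\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent{\bf Proof}.\\}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathbb E}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Non linear eigenvalues in every dimension:\\ existence, Weyl law and completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the pencil $-\Delta+(P(x)-\lambda)^2$ has infinitely many eigenvalues for every elliptic polynomial $P$ of degree $m\geq2$, in every dimension. This settles a conjecture of Chanillo-Helffer-Laptev and Helffer-Robert-Wang. We also prove that the eigenvalues accumulate along two explicit rays, that they obey a Weyl law, and that the generalized eigenfunctions are complete. The existence result extends to large classes of non elliptic polynomials, and gives the exact Gevrey index of the associated sums of squares.
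\end{abstract}

\section{Introduction}

Since the example of Baouendi and Goulaouic \cite{BG}, non analytic solutions for sums of squares of vector fields have often been built from eigenfunctions of an operator depending polynomially on a spectral parameter. An example proposed by Helffer \cite{He} leads to the family
\begin{equation}
H(\lambda)=-\Delta+(P(x)-\lambda)^2\;,
\end{equation}
where $P$ is a real polynomial on $\R^n$ of degree $m\geq2$, with principal part $P_m$. A complex number $\lambda$ is an \emph{eigenvalue} if $H(\lambda)u=0$ for some $u\in\mathcal S(\R^n)\setminus\{0\}$. We call $P$ \emph{elliptic} if $P_m(x)>0$ for $x\neq0$. (For $n\geq 2$, the case of any $P_m$ without real zeros $x\neq0$ reduces to this one by a change of sign.)

The case $n=1$, $P=x^m$, is well understood. Pham The Lai and Robert \cite{PR} obtained the first existence and completeness theorem, Christ \cite{Chr} proved existence for all $m\geq2$, and Yu \cite{Yu} found the asymptotics of the eigenvalues.

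In higher dimension, Chanillo, Helffer and Laptev \cite{CHL} deduced from Lidskii's Theorem that there is an eigenvalue when $P$ is homogeneous and elliptic, if $n=2$, $m\geq4$ or $n=3$, $m\geq6$. They suggested that these restrictions on $n$ and $m$ should be unnecessary. Helffer, Robert and Wang \cite{HRW} restated the conjecture and proved it for $n$ even, allowing lower order terms, and Robert \cite{Ro} found the order of magnitude of the counting function in that case. For $n$ odd, the leading coefficient of their trace expansion vanishes. By computing further coefficients, Aboud and Robert \cite{AR} treated $n=3$ and some classes of polynomials for $n=5,7$. To our knowledge the other odd dimensional cases have remained open. So have the completeness problem and the asymptotic location of the eigenvalues for every $n\geq2$ (see \cite{Ro,AR} and the numerical studies \cite{AJMR,AJR}).

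We answer these three questions. Let
\begin{equation}
\rho=\frac{n(m+1)}m\;,\qquad \beta=\frac{m\pi}{2(m+1)}\;.
\end{equation}
For \emph{every} $n\geq1$ and \emph{every} elliptic $P$, homogeneous or not, we prove the following.
\begin{enumerate}
\item There are infinitely many eigenvalues $\lambda_j$ (Theorem \ref{ThEx}).
\item They satisfy $|\arg\lambda_j|\to\beta$ and, as $R\to+\infty$ (Theorem \ref{ThWeyl}),
$$
\#\{j:|\lambda_j|\leq R\}\sim\frac2{(2\pi)^n}\vol\{(x,\xi):|\xi|+P_m(x)\leq1\}\;R^\rho\;.
$$
\item The generalized eigenfunctions span a dense subspace of $L^2(\R^n)$ (Theorem \ref{ThComp}).
\end{enumerate}
Theorem \ref{ThEx} also covers many non elliptic polynomials. Among them are all non degenerate quadratic forms and a dense open set of the forms of any even degree. We do not reach all homogeneous polynomials (see Remark \ref{RemOpen}).

We start from the reduction to a compact operator used in \cite{CHL}. The selfadjoint operator $L=-\Delta+P^2$ has form domain $\V=\{u\in H^1:Pu\in L^2\}$ and is invertible (Lemma \ref{LemLow}). We regard $H(\lambda)$ as a map from $\V$ to its dual $\V'$ and put
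$$
A=L^{-1}\;,\quad B=A^{\frac12}PA^{\frac12}\;,\quad T(\lambda)=A^{\frac12}H(\lambda)A^{\frac12}=I-2\lambda B+\lambda^2A\;.
$$
The operator $\D=\begin{pmatrix}2B&A^{\frac12}\\-A^{\frac12}&0\end{pmatrix}$ on $L^2\oplus L^2$ satisfies
\begin{equation}\label{fact}
I-\lambda\D=\begin{pmatrix}I&-\lambda A^{\frac12}\\0&I\end{pmatrix}
\begin{pmatrix}T(\lambda)&0\\0&I\end{pmatrix}
\begin{pmatrix}I&0\\\lambda A^{\frac12}&I\end{pmatrix}.
\end{equation}
For each class of polynomials considered, we shall check the Schatten class condition
\begin{equation}\label{S}
A^{\frac12}\in\mathcal C_p\quad\mbox{for some integer }p\geq2\;.
\end{equation}
Since $PA^{\frac12}$ is bounded, $B$ and $\D$ are then in $\mathcal C_p$, and the kernel of $H(\lambda)$ in $\V$ lies in $\mathcal S(\R^n)$ (Appendix \ref{AppC}). Hence the $\lambda_j$ are the inverses of the non zero eigenvalues of $\D$. We repeat them according to algebraic multiplicity. As $\D$ is real, they come in conjugate pairs.

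The use of Lidskii's Theorem is taken from \cite{CHL}, and the semiclassical scaling from \cite{HRW}. The new point in the existence proof is a formula, in terms of the heat kernel, for sums over the eigenvalues \emph{in the upper half plane only}. This avoids a cancellation between $\lambda_j$ and $\bar\lambda_j$ which occurs in odd dimension. The other results also use a complex deformation of $\R^n$ adapted to $P$.

Below, $\jp x=(1+|x|^2)^{\frac12}$, $\|\cdot\|$ is the $L^2$ norm, and $c,C$ are positive constants which may change from line to line.

\section{Lidskii's Theorem in a half plane}

\begin{lemma}\label{LemLow}
There are $c,C>0$ such that, for all real $\lambda$,
$$
H(\lambda)\geq c\;,\qquad L\leq C\jp\lambda^2H(\lambda)\;.
$$
Every eigenvalue satisfies $(\im\lambda_j)^2\geq c$.
\end{lemma}
\begin{proof}
Let $Q$ be a unit cube. Translations do not change $P_m$, so $\|P-\lambda\|_{L^2(Q)}\geq c_0>0$ uniformly in $Q$ and $\lambda$. The polynomial $g=c_0(P-\lambda)/\|P-\lambda\|_{L^2(Q)}$ satisfies $|g|\leq|P-\lambda|$ and $\sup_Q|g|\leq C$. If $u_Q$ is the mean of $u$ on $Q$, Poincar\'e's inequality gives
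$$
c_0|u_Q|=\|gu_Q\|_{L^2(Q)}\leq\|(P-\lambda)u\|_{L^2(Q)}+C\|\nabla u\|_{L^2(Q)}\;.
$$
A second use of Poincar\'e's inequality and a summation over cubes yield $H(\lambda)\geq c$. The other claims follow from $L\leq2H(\lambda)+2\lambda^2$ and $\re H(\lambda_j)=H(\re\lambda_j)-(\im\lambda_j)^2$.
\end{proof}

For $t>0$ and $\lambda$ real, let $\Theta(t,\lambda)=\Tr e^{-tH(\lambda)}$. Let $b$ be the Brownian bridge of Appendix \ref{AppB}, and introduce the mean and the variance of $P$ along a path:
\begin{equation}\label{MV}
M=\int_0^1P(x+\sqrt t\,b(r))\,dr\;,\qquad V=\int_0^1\big(P(x+\sqrt t\,b(r))-M\big)^2dr\;.
\end{equation}
In the Feynman-Kac formula, $\lambda$ then appears only through a Gaussian:
\begin{equation}\label{FK}
\Theta(t,\lambda)=(4\pi t)^{-\frac n2}\int_{\R^n}\E\big[e^{-t(M-\lambda)^2-tV}\big]\,dx\;.
\end{equation}
We assume (\ref{S}) in the rest of this section.

\begin{lemma}\label{LemDer}
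For every $k\geq0$,
\begin{equation}\label{der}
|\partial_\lambda^k\Theta(t,\lambda)|\leq C_k\,t^{\frac k2}\,\Theta(t/2,\lambda)\;.
\end{equation}
If $k\geq p$, then $\int_0^\infty|\partial_\lambda^k\Theta(t,\lambda)|\,\frac{dt}t\leq C\jp\lambda^k$.
\end{lemma}
\begin{proof}
We differentiate (\ref{FK}) and use $|\partial_\lambda^ke^{-t(M-\lambda)^2}|\leq C_kt^{\frac k2}e^{-t(M-\lambda)^2/2}$ and $V\geq V/2$. This bounds the derivative by $C_kt^{\frac k2}\Tr e^{-t(-\Delta+(P-\lambda)^2/2)}$, and (\ref{der}) follows by the min-max principle. The integral is thus at most $C\Tr H(\lambda)^{-\frac k2}$, which is $O(\jp\lambda^k)$ by Lemma \ref{LemLow} and (\ref{S}).
\end{proof}

\begin{lemma}\label{LemLid}
For $k=2p+2$ and $\lambda$ real,
\begin{equation}\label{lid}
(k-1)!\sum_j(\lambda_j-\lambda)^{-k}=\int_0^\infty\partial_\lambda^k\Theta(t,\lambda)\,\frac{dt}t\;.
\end{equation}
\end{lemma}
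\begin{proof}
For $s\geq0$, the operator $T_s=T(\lambda)+sA$ is positive and invertible. Let $F(\lambda,s)=\log\det_pT_s$ and $T'=\partial_\lambda T$. In formula (\ref{ddet}), the terms which do not contain $T_s^{-1}$ are polynomials in $(\lambda,s)$, and they disappear after enough differentiations. We get
\begin{equation}\label{Fl}
\partial_\lambda^kF=\Tr\partial_\lambda^{k-1}(T_s^{-1}T')\;,
\end{equation}
\begin{equation}\label{Fs}
(-1)^{p-1}\partial_s^pF=(p-1)!\Tr(H(\lambda)+s)^{-p}=\int_0^\infty t^{p-1}e^{-ts}\Theta(t,\lambda)\,dt\;.
\end{equation}
We show that both sides of (\ref{lid}) equal $-\partial_\lambda^kF(\lambda,0)$.

For the left hand side this is a known identity (see \cite[Section 2]{AR}), whose proof we recall. The operator $X=\D(I-\lambda\D)^{-1}$ satisfies $\partial_\lambda^{k-1}X=(k-1)!X^k$. By Lidskii's Theorem, the left hand side is therefore $\Tr\partial_\lambda^{k-1}X$. By (\ref{fact}), the diagonal entries of $X$ are $T^{-1}(2B-\lambda A)$ and $-\lambda A^{\frac12}T^{-1}A^{\frac12}$. Each term of $\partial_\lambda^{k-1}(\lambda T^{-1})$ has at least $p$ factors in $\mathcal C_p$, so cyclicity applies and gives $\Tr\partial_\lambda^{k-1}X=-\Tr\partial_\lambda^{k-1}(T^{-1}T')$.

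For the right hand side, (\ref{Fs}) and Lemma \ref{LemDer} show that
$$
s\mapsto\partial_\lambda^kF(\lambda,s)+\int_0^\infty e^{-ts}\,\partial_\lambda^k\Theta(t,\lambda)\,\frac{dt}t
$$
has zero $p$-th derivative. It is enough to see that this polynomial tends to $0$ as $s\to+\infty$. The integral does, by dominated convergence. Let $S=(H(\lambda)+s)^{-\frac12}$ and $U=L^{\frac12}S$, so that
$$
T_s^{-1}=UU^*\;,\qquad U^*T'U=2S(\lambda-P)S\;,\qquad U^*T''U=2S^2\;.
$$
By (\ref{Fl}), $\partial_\lambda^kF$ is a linear combination of traces of products of $k_1$ factors $S(\lambda-P)S$ and $k_2$ factors $S^2$, with $k_1+2k_2=k$. Since $(\lambda-P)S$ is a contraction, H\"older's inequality gives $|\partial_\lambda^kF|\leq C\Tr S^k$, which tends to $0$.
\end{proof}

Our test functions will be
\begin{equation}\label{Psi}
\Psi(w)=\int_0^\infty\chi(z)e^{izw}\,dz\;,\qquad\chi\in C_0^\infty(]0,+\infty[)\;.
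\end{equation}
They are entire and rapidly decreasing in $\{\im w\geq0\}$, and each of them has a primitive of the same form.

\begin{proposition}\label{PropTr}
For $\Psi$ as in (\ref{Psi}),
\begin{equation}\label{trace}
\sum_{\im\lambda_j>0}\Psi(\lambda_j)=\frac1{2\pi i}\int_0^\infty\Big(\int_\R\Psi'(\lambda)\,\Theta(t,\lambda)\,d\lambda\Big)\frac{dt}t\;.
\end{equation}
\end{proposition}
\begin{proof}
Choose $\tilde\Psi$ of the form (\ref{Psi}) with $\tilde\Psi^{(k-1)}=\Psi$. We multiply (\ref{lid}) by $\tilde\Psi(\lambda)/2\pi i$ and integrate over $\R$. By Lemma \ref{LemLow}, $|\lambda_j|\leq C\jp\lambda|\lambda_j-\lambda|$. Since $\sum|\lambda_j|^{-k}<\infty$, the series can be integrated term by term. Closing the contour upwards, and recalling that $k$ is even, we find $\Psi(\lambda_j)$ if $\im\lambda_j>0$ and $0$ otherwise. On the right hand side, Lemma \ref{LemDer} allows us to exchange the integrals, and we integrate by parts $k$ times in $\lambda$.
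\end{proof}

\section{Application to the existence of eigenvalues}

We consider three situations:
\begin{itemize}
\item[(H1)] $P$ is elliptic;
\item[(H2)] $P$ is homogeneous and $\vol\{|P|\leq1\}<\infty$;
\item[(H3)] $P$ is homogeneous and $\nabla P(x)\neq0$ for $x\neq0$.
\end{itemize}
In each of them we give a meaning to $\kappa(P)=\int e^{iP_m(x)}dx$. Under (H1) or (H2), with $v_\pm=\vol\{0<\pm P_m\leq1\}$, we put
\begin{equation}\label{kappa}
\kappa(P)=\lim_{\epsilon\to0^+}\int e^{iP_m-\epsilon|P_m|}dx=\Gamma\Big(1+\frac nm\Big)\Big(v_+e^{\frac{i\pi n}{2m}}+v_-e^{-\frac{i\pi n}{2m}}\Big)\;.
\end{equation}
Under (H3), we put $\kappa(P)=\lim_{\epsilon\to0}\int e^{iP(x)}\phi(\epsilon x)\,dx$, where $\phi\in C_0^\infty$ equals $1$ near $0$. The existence of this limit is recalled below.

\begin{proposition}\label{PropAs}
Under any of these hypotheses, (\ref{S}) holds and
\begin{equation}\label{asym}
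\lim_{R\to+\infty}R^{-\rho}\sum_{\im\lambda_j>0}\Psi(\lambda_j/R)=c_n\,\kappa(P)\int_0^\infty\chi(z)z^{-\rho}\,dz\;,
\end{equation}
where $c_n=\Gamma(\frac{n+1}2)\pi^{-\frac{n+1}2}=(2\pi)^{-n}\int_{\R^n}e^{-|\xi|}d\xi$.
\end{proposition}
\begin{proof}
For $R\geq1$, let
$$
P_R(x)=R^{-1}P(R^{\frac1m}x)\;,\quad h=R^{-1-\frac1m}\;,\quad\Theta_R(t,\lambda)=R^{-\rho}\,\Theta(t/R^2,R\lambda)\;.
$$
By dilation, $\Theta_R$ is given by (\ref{FK}), with $P(x+\sqrt t\,b)$ replaced by $P_R(x+h\sqrt t\,b)$ in (\ref{MV}). Once (\ref{S}) is known, (\ref{trace}) shows that the quantity in the limit (\ref{asym}) is $\int_0^\infty Y_R(t)\frac{dt}t$, where
$$
Y_R(t)=\frac1{2\pi i}\int_\R\Psi'(\lambda)\Theta_R(t,\lambda)\,d\lambda\;.
$$
We shall bound $Y_R$ by a fixed function in $L^1(dt/t)$ and show that
\begin{equation}\label{Ylim}
Y_R(t)\to\kappa(P)(4\pi t)^{-\frac{n+1}2}\int_0^\infty z^{1-\frac nm}e^{-z^2/4t}\chi(z)\,dz\;.
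\end{equation}
This implies (\ref{asym}), because $\int_0^\infty(4\pi t)^{-\frac{n+1}2}ze^{-z^2/4t}\frac{dt}t=c_nz^{-n}$. We shall use the identity
\begin{equation}\label{gauss}
\frac1{2\pi i}\int_\R\Psi'(\lambda)e^{-t(M-\lambda)^2}d\lambda=(4\pi t)^{-\frac12}\int_0^\infty z\chi(z)e^{-z^2/4t}e^{izM}dz\;.
\end{equation}

\paragraph{The cases (H1) and (H2).}
Here $\vol\{|P_R|\leq r\}\leq Cr^{\frac nm}$ for $r,R\geq1$. By (\ref{GT}),
\begin{equation}\label{up}
\Theta_R(t,\lambda)\leq(4\pi t)^{-\frac n2}\int e^{-t(P_R-\lambda)^2}dx\leq C\jp\lambda^{\frac nm}\big(t^{-\frac n2}+t^{-\frac\rho2}\big)\;.
\end{equation}
Taking $R=1$ and $\lambda=0$, we see that $L$ has at most $Cr^\rho$ eigenvalues below $r^2$. So the singular values of $A^{\frac12}$ satisfy
\begin{equation}\label{sing}
s_j(A^{\frac12})\leq Cj^{-\frac1\rho}\;,
\end{equation}
and (\ref{S}) holds. For $t\geq1$, (\ref{up}) gives $|Y_R(t)|\leq Ct^{-\frac n2}$. For $t\leq1$, we move $k>\rho$ derivatives onto $\Theta_R$, which also satisfies (\ref{der}), and get $|Y_R(t)|\leq Ct^{\frac{k-\rho}2}$. This is the required domination.

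Next, $\Theta_R(t,\lambda)$ tends to $(4\pi t)^{-\frac n2}\int e^{-t(P_m-\lambda)^2}dx$. Indeed, the lower bound is Fatou's Lemma in (\ref{FK}). The upper bound follows from the first inequality in (\ref{up}), since $P_R=P_m$ under (H2), while $P_R\to P_m$ and $P_R\geq c|x|^m-C$ under (H1). By (\ref{gauss}),
$$
Y_R(t)\to(4\pi t)^{-\frac{n+1}2}\int_{\R^n}\Big(\int_0^\infty z\chi(z)e^{-z^2/4t}e^{izP_m(x)}dz\Big)dx\;.
$$
We insert $e^{-\epsilon|P_m|}$, exchange the integrals and let $\epsilon\to0$. This gives (\ref{Ylim}).

\paragraph{The case (H3).}
Let $Z$ be a smooth vector field equal to $\nabla P/|\nabla P|$ for $|x|\geq1$. For $u\in C_0^\infty$ and $\lambda$ real,
$$
\int(Z\cdot\nabla P)|u|^2=-\int(P-\lambda)\,{\rm div}(|u|^2Z)\leq C\|(P-\lambda)u\|\,(\|\nabla u\|+\|u\|)\;.
$$
With Lemma \ref{LemLow}, this shows that $H(\lambda)\geq c(-\Delta+(P-\lambda)^2+|x|^{m-1})$. Hence, by (\ref{GT}),
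$$
\Theta_R(t,\lambda)\leq Ct^{-\frac n2}\int e^{-ct((P-\lambda)^2+h|x|^{m-1})}dx\;.
$$
This gives (\ref{S}) as before, and also
\begin{equation}\label{large}
|Y_R(t)|\leq C\int_\R\Theta_R(t,\lambda)\,d\lambda\leq Ct^{-\frac{n+1}2}(ht)^{-\frac n{m-1}}\;.
\end{equation}
In particular $\E[e^{-tV}]$ is integrable in $x$. So (\ref{gauss}) and Fubini's Theorem give
$$
Y_R(t)=(4\pi t)^{-\frac{n+1}2}\int_0^\infty z\chi(z)e^{-z^2/4t}\Big(\int e^{izP(x)}a(x)\,dx\Big)dz\;,
$$
with $a=\E[e^{iz(M-P)-tV}]$.

Suppose that $ht\leq1$, so that also $h\sqrt t\leq1$, and let $K=(1+\sup|b|)^m$. We have $tV=\int_0^1g(x,r)^2dr$, where $g=\sqrt t\,(P(x+h\sqrt t\,b(r))-M)$. Both $M-P$ and $g$ are real polynomials in $x$ of degree at most $m-1$. Their coefficients are $O(h\sqrt tK)$ and $O(htK)$ respectively. All derivatives of $g\mapsto e^{-\int g^2}$ are bounded on the real space $L^2(0,1)$, and all moments of $K$ are finite. Therefore
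\begin{equation}\label{amp}
|\partial^\alpha a(x)|\leq C_\alpha\jp x^{(m-2)|\alpha|}\;,
\end{equation}
uniformly for $ht\leq1$ and $z\in{\rm supp}\,\chi$. For fixed $t$, $a\to1$ in $C^\infty(\R^n)$ as $h\to0$.

Away from $x=0$ we integrate by parts, using the field $(iz|\nabla P|^2)^{-1}\nabla P\cdot\nabla$. Its coefficients are homogeneous of degree $1-m$, so by (\ref{amp}) each step gains a factor $\jp x^{-1}$. After $n+1$ steps the integrand has a fixed integrable bound. Applied to $\phi(\epsilon x)$, this proves that $\kappa(P)$ exists. Applied to $a(x)\phi(\epsilon x)$ with $\epsilon\to0$, it shows that $\int e^{izP}a\,dx$ is bounded and tends to $z^{-\frac nm}\kappa(P)$ as $h\to0$. We obtain (\ref{Ylim}), and $|Y_R(t)|\leq Ct^{-\frac{n+1}2}e^{-c/t}$ for $ht\leq1$. For $ht\geq1$ the same bound follows from (\ref{large}).
\end{proof}

If there were finitely many eigenvalues, the limit in (\ref{asym}) would be zero for all $\chi$. It remains to decide when $\kappa(P)\neq0$. By (\ref{kappa}), this holds under (H1), and under (H2) if $P$ does not change sign.

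If (H2) holds and $P$ changes sign, then $n<m$. This is clear for $n=1$. For $n\geq2$, $P$ is a Lipschitz function taking both signs on the connected sphere $S^{n-1}$, so $\{|P|\leq\epsilon\}\cap S^{n-1}$ has measure at least $c\epsilon$ for small $\epsilon$. The finiteness of $\int_{S^{n-1}}|P|^{-\frac nm}=n\vol\{|P|\leq1\}$ then forces $n<m$. Hence $\re\kappa(P)>0$ by (\ref{kappa}). We have obtained the following result.

\begin{theorem}\label{ThEx}
Let $n\geq1$ and $m\geq2$. Suppose that $P$ satisfies (H1), or (H2), or (H3) with $\kappa(P)\neq0$. Then there are infinitely many $\lambda\in\mathbb C$ for which
$$
-\Delta u+(P(x)-\lambda)^2u=0
$$
has a solution $u\in\mathcal S(\R^n)$, $u\not\equiv0$.
\end{theorem}

\begin{remark}\rm
For a non degenerate quadratic form, and for $\sum_j\pm x_j^m$, the number $\kappa(P)$ is a product of non zero one dimensional integrals, so the theorem applies.

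For $m$ even it applies to a dense open set of forms of degree $m$. Indeed, (H3) defines a dense open set, on which $\kappa$ is continuous. Fix $P$ in this set. The function $w\mapsto\int e^{i(P+w|x|^m)}dx$ is holomorphic for $\im w>0$. By scaling, it is non zero at $w=is$ for large $s$. By integration by parts, it extends continuously to small real $w$, with value $\kappa(P+w|x|^m)$. This value cannot therefore vanish on an interval.
\end{remark}

\begin{remark}\label{RemOpen}\rm
One may expect the conclusion for every homogeneous $P$ of degree $m\geq2$ which is invariant under no non zero translation. We have not proved this. The cases left are those where (H3) holds with $\kappa(P)=0$, and those where (H2) and (H3) both fail.
\end{remark}

\section{Complex dilations}

In this section and the next two, $P$ is elliptic. We use the method of Aguilar and Combes \cite{AC}, with a non linear distortion as in \cite{Hu}. The distortion is chosen to remove the lower order terms of $P$ near infinity. For homogeneous $P$ it is simply $y\mapsto e^\tau y$.

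Let $\theta_0=\frac\pi{2(m+1)}$, so that $\beta=m\theta_0=\frac\pi2-\theta_0$. We fix $\epsilon\in\,]0,\beta[$ and put
$$
\Omega=\{\tau\in\mathbb C:\ |\re\tau|<1\,,\ |\im\tau|<\theta_0-\tfrac\epsilon{2m}\}\;,\qquad\alpha=(m+1)\im\tau\;.
$$
On $\Omega$ we have $|\alpha|\leq\frac\pi2-\frac\epsilon2$.

\paragraph{The deformation.}
Let $P_j$ be the homogeneous parts of $P$. By the implicit function theorem, the equation $\sum_j\eta^{m-j}\sigma^jP_j(\omega)=P_m(\omega)$ has a solution $\sigma(\eta,\omega)$ with $\sigma(0,\omega)=1$. It is holomorphic for small $\eta$, smooth in $\omega\in S^{n-1}$, and real for real $\eta$. Let $\psi$ be a real smooth function, equal to $0$ on $[0,1]$ and to $1$ on $[2,+\infty[$. For small $\delta>0$, we set
$$
\Phi_\tau(y)=e^\tau y\,\Big(1+\psi(\delta|y|)\big(\sigma(e^{-\tau}/|y|,\,y/|y|)-1\big)\Big)\;.
$$
This is holomorphic in $\tau\in\Omega$. Uniformly in $y,\tau,\delta$, we have
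$$
\Phi_\tau(y)=e^\tau y+O(1)\;,\quad D\Phi_\tau=e^\tau(I+O(\delta))\;,\quad|\partial_\tau\Phi_\tau|\leq C\jp y\;,
$$
and by construction
\begin{equation}\label{PPhi}
P(\Phi_\tau(y))=e^{m\tau}P_m(y)\qquad\mbox{for }|y|\geq2/\delta\;.
\end{equation}
For real $\tau$, $\Phi_\tau$ is a diffeomorphism of $\R^n$, and composition with it is an isomorphism of $L^2$ and of $\V$. Let
$$
J_\tau=\det(e^{-\tau}D\Phi_\tau)\;,\quad G_\tau=e^{2\tau}J_\tau\,({}^t\!D\Phi_\tau\,D\Phi_\tau)^{-1}\;,\quad q=e^\tau(P\circ\Phi_\tau-\lambda)\;,
$$
and define $H_\tau(\lambda):\V\to\V'$ by
$$
\langle H_\tau(\lambda)u,v\rangle=\int\big(G_\tau\nabla u\cdot\nabla\bar v+J_\tau q^2u\bar v\big)\,dy\;.
$$
For real $\tau$, a change of variables shows that
\begin{equation}\label{equiv}
H(\lambda)u=f\iff H_\tau(\lambda)(u\circ\Phi_\tau)=f_\tau:=e^{2\tau}J_\tau\,f\circ\Phi_\tau\;.
\end{equation}
We have $G_\tau=I+O(\delta)$ and $J_\tau=1+O(\delta)$. We fix $\delta$ so that these errors are at most $\frac12\sin\frac\epsilon4$. Since $q=e^{(m+1)\tau}P_m+O(\jp\lambda)$, we then have
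\begin{equation}\label{gar}
\re\big(e^{-i\alpha}G_\tau\xi\cdot\bar\xi\big)\geq c|\xi|^2\;,\qquad\re\big(e^{-i\alpha}J_\tau q^2\big)\geq c\jp y^{2m}-C\jp\lambda^2\;.
\end{equation}

\begin{lemma}\label{LemInv}
For $\tau\in\Omega$, $H_\tau(\lambda)$ is Fredholm of index $0$. It is invertible if and only if $H(\lambda)$ is.
\end{lemma}
\begin{proof}
We have $\re(e^{-i\alpha}e^{2\tau}J_\tau)\geq c$. By (\ref{gar}) and the Lax-Milgram Lemma, there is $s>0$ such that $H_\tau(\lambda)+se^{2\tau}J_\tau$ is invertible for all $\tau\in\Omega$. As $\V$ embeds compactly in $L^2$, the first claim follows. By (\ref{S}),
$$
K_\tau=(H_\tau(\lambda)+se^{2\tau}J_\tau)^{-1}e^{2\tau}J_\tau
$$
is a holomorphic family in $\mathcal C_p(L^2)$. Moreover $H_\tau(\lambda)$ is invertible exactly when $\det_p(I-sK_\tau)\neq0$. For real $\tau$, $K_\tau$ is similar to $(H(\lambda)+s)^{-1}$ by (\ref{equiv}). The determinant is thus constant for real $\tau$, hence on $\Omega$.
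\end{proof}

\begin{lemma}\label{LemRes}
Let $\lambda=re^{i\gamma}$, with $|\gamma|\leq\pi$, $\big||\gamma|-\beta\big|\geq\epsilon$ and $r$ large enough depending on $\epsilon$. Then there is $\theta\in\R$, with $i\theta\in\Omega$, such that $H_{i\theta}(\lambda)$ is invertible and $\|H_{i\theta}(\lambda)^{-1}\|_{L^2\to L^2}\leq C$.

Moreover, $T(\lambda)^{-1}$ is uniformly bounded for large $\lambda$ on the rays $\gamma=\pm\frac{3\pi}5$.
\end{lemma}
\begin{proof}
By conjugation we may take $\gamma\geq0$. In view of Lemma \ref{LemInv}, an a priori estimate is enough.

If $\gamma\leq\beta-\epsilon$, we choose $\theta=\gamma/m$. By (\ref{PPhi}), $q=e^{i\alpha}(P_m-r)$ outside a fixed ball. Inside this ball, $q=e^{i\alpha}(P_m-r)(1+O(1/r))$. For large $r$ we get
$$
\re e^{-i\alpha}\langle H_{i\theta}(\lambda)u,u\rangle\geq c\big(\|\nabla u\|^2+\|(P_m-r)u\|^2\big)\geq c'\|u\|^2\;,
$$
where we applied Lemma \ref{LemLow} to $P_m$.

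If $\beta+\epsilon\leq\gamma\leq\pi$, we choose $\theta=\theta_0-\epsilon/m$. Then
$$
q=e^{i\alpha}P_m+re^{i(\gamma+\theta-\pi)}+O(1)\;,
$$
and both angles have modulus at most $\frac\pi2-\frac\epsilon2$. For large $r$ it follows that
$$
|\arg q|\leq\tfrac\pi2-\tfrac\epsilon4\;,\qquad|q|\geq c(\jp y^m+r)\;,\qquad|\nabla q|\leq C|q|\;.
$$
The function $v=uq/|q|$ then satisfies $\|v\|_\V\leq C\|u\|_\V$ and
$$
\re\langle H_{i\theta}(\lambda)u,v\rangle\geq c\big(\|\nabla u\|^2+\|qu\|^2\big)-C\|u\|\,\|\nabla u\|\geq c'\|u\|_\V^2\;.
$$
So the inverse is uniformly bounded from $\V'$ to $\V$.

When $\gamma=\frac{3\pi}5$ and $r$ is large, the function $q=P-\lambda$ has the same three properties, with a fixed angle less than $\frac\pi2$. The last computation then applies to $H(\lambda)$ itself, and bounds $T(\lambda)^{-1}$.
\end{proof}

The next lemma carries these bounds back to real space, with a loss whose order does not depend on $n$. Let $\mathcal F$ be the space of products of polynomials with $e^{-x\cdot x}$. It is dense in $L^2$.

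\begin{lemma}\label{LemExp}
For $f\in\mathcal F$ and $\lambda$ as in Lemma \ref{LemRes},
$$
\|H(\lambda)^{-1}f\|_\V\leq C_f\exp\big(C|\lambda|^{1+\frac1m}\big)\;.
$$
\end{lemma}
\begin{proof}
Since $|\im\tau|<\frac\pi6$, the family $\jp y^2f_\tau$ is bounded and holomorphic in $L^2$. By Lemmas \ref{LemInv} and \ref{LemRes}, $u_\tau=H_\tau(\lambda)^{-1}f_\tau$ is holomorphic from $\Omega$ to $\V$, and $\|u_{i\theta}\|\leq C_f$. For real $\tau$ we have $u_\tau=u\circ\Phi_\tau$, where $u=H(\lambda)^{-1}f$ is smooth. Hence
\begin{equation}\label{transport}
\partial_\tau u_\tau=\big((D\Phi_\tau)^{-1}\partial_\tau\Phi_\tau\big)\cdot\nabla u_\tau\;.
\end{equation}
Both sides are holomorphic with values in $L^2_{loc}$, so (\ref{transport}) holds on $\Omega$.

We test the equation for $u_\tau$ against $w^2u_\tau$, where $w=\min(\jp y,K)$ and $K\geq1$. By (\ref{gar}),
$$
\|w\nabla u_\tau\|^2+\|w^{m+1}u_\tau\|^2\leq C\jp\lambda^2\|wu_\tau\|^2+C\big(\|w\nabla u_\tau\|+C_f\big)\|u_\tau\|\;.
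$$
Young's inequality gives $C\jp\lambda^2w^2\leq w^{2m+2}+C'\jp\lambda^{2+\frac2m}$. Letting $K\to\infty$ and using (\ref{transport}), we find
$$
\|\partial_\tau u_\tau\|\leq C\|\jp y\nabla u_\tau\|\leq C\jp\lambda^{1+\frac1m}\|u_\tau\|+C_f\;.
$$
Gronwall's Lemma on the segment from $i\theta$ to $0$ gives the stated bound for $\|u_0\|$. By (\ref{gar}) it also holds for $\|u_0\|_\V$, and so for $\|u\|_\V$.
\end{proof}

\section{Application to the distribution of the eigenvalues}

\begin{theorem}\label{ThWeyl}
Let $P$ be elliptic of degree $m\geq2$ on $\R^n$. For each $\epsilon>0$, all but finitely many eigenvalues satisfy $\big||\arg\lambda_j|-\beta\big|<\epsilon$. Moreover, $N(R)=\#\{j:|\lambda_j|\leq R\}$ satisfies
$$
\lim_{R\to+\infty}R^{-\rho}N(R)=\frac2{(2\pi)^n}\vol\{(x,\xi)\in\R^{2n}:\ |\xi|+P_m(x)\leq1\}\;.
$$
\end{theorem}
\begin{proof}
The first statement follows from Lemmas \ref{LemInv} and \ref{LemRes}.

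By (\ref{sing}), $s_j(\D)\leq Cj^{-\frac1\rho}$. We order the $\lambda_j$ by increasing modulus. Weyl's inequality gives $|\lambda_j|^{-j}\leq C^j(j!)^{-\frac1\rho}$, so $N(R)\leq CR^\rho$. The positive measures
$$
\mu_R=R^{-\rho}\sum_{\im\lambda_j>0}\delta_{\lambda_j/R}
$$
therefore satisfy $\mu_R\{|w|\leq r\}\leq Cr^\rho$. Consider any vague limit of $\mu_R$ along a sequence $R\to+\infty$. By the first statement, it is the image under $r\mapsto e^{i\beta}r$ of a measure $\nu$ on $[0,+\infty[$, with $\nu[0,r]\leq Cr^\rho$.

Since $\Psi$ is rapidly decreasing, the limit in (\ref{asym}) equals $\int\Psi(e^{i\beta}r)\,d\nu(r)$. Now $\chi$ is arbitrary, $ie^{i\beta}=-e^{-i\theta_0}$ and $\rho\theta_0=\frac{\pi n}{2m}$. Using (\ref{kappa}), we obtain
$$
\int_0^\infty e^{-\zeta r}d\nu(r)=c_n\,\Gamma\Big(1+\frac nm\Big)v_+\,\zeta^{-\rho}
$$
for $\zeta=e^{-i\theta_0}z$, $z>0$. By analyticity this holds for $\re\zeta>0$. For $\zeta>0$, the right hand side is $(2\pi)^{-n}\iint e^{-\zeta(|\xi|+P_m(x))}dx\,d\xi$. By uniqueness for the Laplace transform,
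$$
\nu[0,r]=(2\pi)^{-n}\vol\{|\xi|+P_m(x)\leq r\}\;.
$$
So $\nu$ does not depend on the sequence and has no atom. It follows that $R^{-\rho}N(R)=2\mu_R\{|w|\leq1\}$ tends to $2\nu[0,1]$.
\end{proof}

\begin{remark}\rm
For $n=1$ and $P=x^m$, this agrees with the asymptotics of \cite{Yu}. The theorem also explains the parity obstruction in \cite{HRW,AR}. The leading term of $\sum_j(\lambda_j+R)^{-k}$, summed over both rays, carries the factor $\cos(\rho\beta)=\cos\frac{n\pi}2$.
\end{remark}

\section{Application to completeness}

The \emph{generalized eigenfunctions} at $\lambda_j$ are the coefficients of the $\V$-valued polynomials $u(\lambda)=\sum_{l=0}^du_l(\lambda-\lambda_j)^l$ such that $H(\lambda)u(\lambda)=O(|\lambda-\lambda_j|^{d+1})$. The classical argument \cite{DS}, used in \cite{PR} for $n=1$, needs polynomial resolvent bounds on rays less than $\pi/\rho$ apart. We first use Lemma \ref{LemExp} to lower the order of growth to $1+\frac1m$. Four rays then suffice in any dimension.

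\begin{theorem}\label{ThComp}
Let $P$ be elliptic of degree $m\geq2$ on $\R^n$. Then the root vectors of $\D$ span a dense subspace of $L^2\oplus L^2$. The generalized eigenfunctions of $H(\lambda)$ span a dense subspace of $\V$, and hence of $L^2(\R^n)$.
\end{theorem}
\begin{proof}
Let $\mathbf g$ be orthogonal to the root vectors of $\D$. Let $\mathbf f=(A^{\frac12}f_1,f_2)$ with $f_1,f_2\in\mathcal F$; such vectors are dense. By Appendix \ref{AppA},
$$
\varphi(\lambda)=\langle(I-\lambda\D)^{-1}\mathbf f,\mathbf g\rangle
$$
extends to an entire function, with $|\varphi(\lambda)|\leq Ce^{C|\lambda|^p}$. By (\ref{fact}),
$$
(I-\lambda\D)^{-1}\mathbf f=(L^{\frac12}u,\ f_2-\lambda u)\;,\qquad u=H(\lambda)^{-1}(f_1+\lambda f_2)\;.
$$
So Lemma \ref{LemExp} gives
\begin{equation}\label{order}
|\varphi(\lambda)|\leq C\exp\big(C|\lambda|^{1+\frac1m}\big)
\end{equation}
on each ray with $\arg\lambda\neq\pm\beta$. Finitely many such rays cut the plane into sectors of opening less than $\pi/p$. In the sector with bisector $\arg\lambda=\gamma$, we apply the Phragm\'en-Lindel\"of Theorem to $\varphi(\lambda)\exp(-C'(e^{-i\gamma}\lambda)^{1+\frac1m})$, with $C'$ large. Thus (\ref{order}) holds in the whole plane, and $\varphi$ has order at most $\frac32$.

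By (\ref{fact}) and Lemmas \ref{LemLow} and \ref{LemRes}, $\varphi(\lambda)=O(\jp\lambda^4)$ on the rays $\arg\lambda=0,\pm\frac{3\pi}5,\pi$. The angles between consecutive rays are less than $\frac{2\pi}3$. A second application of the Phragm\'en-Lindel\"of Theorem shows that $\varphi$ is a polynomial of degree at most $4$. Hence $\langle\D^5\mathbf f,\mathbf g\rangle=0$, and by density $(\D^*)^5\mathbf g=0$. Since $A^{\frac12}$ is injective, so is $\D^*$, and $\mathbf g=0$.

Finally, $(v_1,v_2)\mapsto A^{\frac12}v_1$ maps $L^2\oplus L^2$ continuously onto $\V$. By (\ref{fact}) it sends the Jordan chains of $I-\lambda\D$, which span the root spaces of $\D$, to generalized eigenfunctions.
\end{proof}

\section{Application to failure of Gevrey hypoellipticity}

Let $P$ be homogeneous, and consider on $\R^n_x\times\R_y\times\R_z$ the operator
$$
\mathcal L=\sum_{j=1}^nD_{x_j}^2+(P(x)D_y-D_z)^2\;.
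$$
H\"ormander's condition holds with brackets of length at most $m+1$, so $\mathcal L$ is $G^s$ hypoelliptic for $s\geq m+1$ \cite{DZ,ABC}. As observed in \cite{HRW}, for $n\geq2$ the failure of analytic hypoellipticity in open sets already follows from M\'etivier's work \cite{Me}. An eigenvalue gives more: by the standard construction (see \cite{He,CHL}), it determines the exact index at the origin.

\begin{proposition}
Let $P$ be homogeneous and satisfy the hypotheses of Theorem \ref{ThEx}. Then $\mathcal Lu=0$ has a smooth solution near $0$ which is not of class $G^s$ near $0$ for any $s<m+1$. Hence $\mathcal L$ is $G^s$ hypoelliptic if and only if $s\geq m+1$.
\end{proposition}
\begin{proof}
Let $H(\lambda)f=0$ with $f\in\mathcal S(\R^n)\setminus\{0\}$. The function
$$
u(x,y,z)=\int_0^\infty e^{ir^{m+1}y+i\lambda rz-r}f(rx)\,dr
$$
is smooth for $|z\im\lambda|<1$, and $\mathcal Lu=0$ by homogeneity. Since $f$ is analytic, $\partial^\alpha f(0)\neq0$ for some multi-index $\alpha$. We conclude from
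$$
|\partial_x^\alpha\partial_y^ku(0)|=|\partial^\alpha f(0)|\;\big((m+1)k+|\alpha|\big)!\;.
$$
\end{proof}

\appendix
\section{Schatten classes and determinants}\label{AppA}

We use the following facts from \cite{GK} and \cite[Chapter XI]{DS}. Let $K$ be a compact operator. Denote by $\mu_j$ its non zero eigenvalues, with multiplicity and ordered by decreasing modulus, and by $s_j$ its singular values.
\begin{enumerate}
\item If $K\in\mathcal C_1$, then $\Tr K=\sum\mu_j$ (Lidskii).
\item For all $j$, $|\mu_1\cdots\mu_j|\leq s_1\cdots s_j$ (Weyl). If $K\in\mathcal C_p$, then $\sum|\mu_j|^p<\infty$.
\item The regularized determinant $\det_p(I+K)$ is holomorphic on $\mathcal C_p$ and invariant under similarity. It is non zero exactly when $T=I+K$ is invertible, and then
\begin{equation}\label{ddet}
d\log{\det}_pT=\Tr\Big[\Big(T^{-1}-\sum_{j=0}^{p-2}(I-T)^j\Big)dT\Big]\;.
\end{equation}
\item The orthogonal complement of the root vectors of $K$ for non zero eigenvalues is invariant under $K^*$. The restriction $\mathcal N$ of $K^*$ to it has no non zero spectrum. If $K\in\mathcal C_p$, then $\|(I-\lambda\mathcal N)^{-1}\|\leq Ce^{C|\lambda|^p}$.
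\end{enumerate}
In Theorem \ref{ThComp}, the entire extension of $\varphi$ is $\langle\mathbf f,(I-\bar\lambda\mathcal N)^{-1}\mathbf g\rangle$, with $K=\D$.

\section{The Feynman-Kac formula}\label{AppB}

Let $b$ be $\sqrt2$ times the standard Brownian bridge in $\R^n$ on $[0,1]$, and let $\E$ denote the expectation. All moments of $\sup|b|$ are finite. For continuous $W\geq0$ we have, with values in $[0,+\infty]$ (see \cite{Si}),
$$
\Tr e^{-t(-\Delta+W)}=(4\pi t)^{-\frac n2}\int_{\R^n}\E\Big[\exp\Big(-t\int_0^1W(x+\sqrt t\,b(r))\,dr\Big)\Big]dx\;.
$$
Jensen's inequality in $r$ gives the Golden-Thompson-Symanzik bound
\begin{equation}\label{GT}
\Tr e^{-t(-\Delta+W)}\leq(4\pi t)^{-\frac n2}\int_{\R^n}e^{-tW(x)}dx\;.
\end{equation}

\section{Decay of the eigenfunctions}\label{AppC}

Assume (\ref{S}), and let $u\in\V$ satisfy $H(\lambda)u=0$. Put $\phi=\min(|x|,K)$ and $v=e^\phi u$. The real part of $\langle H(\lambda)u,e^{2\phi}u\rangle=0$ gives $\|v\|_\V\leq C_0\|v\|$, with $C_0$ independent of $K$. Since $\V$ embeds compactly in $L^2$, there is $r$ such that $C_0\|w\|_{L^2(|x|>r)}\leq\frac12\|w\|_\V$ for all $w\in\V$. Hence $\|v\|_\V\leq2C_0e^r\|u\|$. Letting $K\to\infty$, we get $e^{|x|}u\in L^2$. Interior elliptic estimates on unit balls for $\Delta u=(P-\lambda)^2u$ have constants growing polynomially with the center. They show that $u\in\mathcal S(\R^n)$.

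\end{document}
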